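# Systems of diagonal equations near the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hasse principle and weak approximation for every highly non-singular system of $r$ diagonal equations of degree $k\ge4$ in at least $2kr+C_k$ variables, where $C_k$ is independent of $r$. This is the square-root barrier of the circle method up to an additive constant. For quartic systems, $8r+11$ variables suffice. We also show that $kr+O_k(1)$ variables suffice to represent almost all locally representable vectors, which is optimal up to the additive constant.

## 1. Introduction

Let $\mathbf a_1,\dots,\mathbf a_s\in\mathbb Z^r$, and consider the system of $r$ diagonal forms
$$F(\mathbf x)=\mathbf a_1x_1^k+\dots+\mathbf a_sx_s^k .$$
The system is *highly non-singular* if any $r$ of the $\mathbf a_j$ are linearly independent. The study of diagonal systems goes back to Davenport and Lewis [10]. Even with square-root cancellation in all minor arc Weyl sums, the classical circle method needs $s\ge 2kr+1$ to solve $F(\mathbf x)=0$. This is the square-root barrier.

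**Previous results.** The barrier was reached for $k=2$ by Cook [9] and for $k=3$ by Brüdern and Wooley [4]. For $k\ge4$, the standard approach [3, 12] reduces to a one-dimensional moment, and so spends on each equation about as many variables as a single equation needs.

For $k=4$, Brüdern and Cook [3] require $s>12r$. Brüdern and Wooley beat this rule for two equations, with $22$ variables [5, 7], and for three equations, with $32$ variables [6]. Wang and Zhao [15] recently treated Waring's problem with $11$ biquadrates. For large $k$, Chow and Dietmann [8] proved $G(k)\ll k$ in Waring's problem. Davidson [11] obtained $G(k)<6.873k$ and applied the underlying moment estimate to systems. To my knowledge, no bound of the shape $(2k+o(1))r$ was known for any $k\ge4$.

**New results.** Let $k\ge4$ and $\Lambda=\log(k^3r)$. Define
$$B=5\quad(k=4),\qquad B=\min\Big\{\lceil k^2\log k\rceil,\ \big\lceil k\sqrt{2r\Lambda}+2k\Lambda\big\rceil+1\Big\}\quad(k\ge5).$$

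**Theorem 1.** *Let $F$ be highly non-singular with $s\ge 2kr+2B+1$. Then the projective variety $F=0$ satisfies the Hasse principle and weak approximation. If it has points over $\mathbb R$ and every $\mathbb Q_p$, then there are $\gg X^{s-kr}$ integer solutions with all $|x_j|\le X$.*

Thus $8r+11$ variables suffice for quartic systems, and $2kr+2k^2\log k+3$ suffice in every degree. Moreover $(2+o(1))kr$ variables suffice whenever $r/\log k\to\infty$. The quartic bound is smaller than $11r$ for all $r\ge4$. It does not improve the known quartic results for $r\le3$.

**Theorem 2.** *Let $F$ be highly non-singular with $s\ge kr+B+1$. Then $F$ takes $\gg X^{kr}$ distinct values on $\mathbb N^s\cap[1,X]^s$. Further, consider the $\mathbf v\in\mathbb Z^r$ with $|\mathbf v|\le N$ for which $F(\mathbf x)=\mathbf v$ is soluble in non-negative reals and in every $\mathbb Z_p$. All but $o(N^r)$ of them are values of $F$ on $\mathbb N^s$.*

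The first assertion is false for $s<kr$, so the coefficient of $r$ is best possible.

The main new ingredient is a growth estimate for the addition of $k$th powers to an arbitrary set of integers. Its simplest form is the following.

**Theorem 3.** *For every finite non-empty $\mathcal Z\subset\mathbb Z$ and every $P\in\mathbb N$,*
$$\big|\mathcal Z+\{1^k,\dots,P^k\}\big|\gg_{k,\varepsilon}P^{-\varepsilon}|\mathcal Z|\min\Big\{P,\ \big(P^k/|\mathcal Z|\big)^{1/(k-1)}\Big\}.$$

**The method.** Give the variables random values of size about $P$, and measure information in units of $\log P$. A variable carries one unit, and an equation has room for $k$ units. After row operations, a new variable occurs in only one equation. Conditionally on the other equations, we are adding a $k$th power to a random integer about which we know nothing.

In §3 we show that this fills a proportion $1/(k-1)$ of the remaining room, up to a maximum of one unit. The proportion $1/k$ would already give $k+o(1)$ variables per equation in Theorem 2. The excess over $1/k$ keeps the total loss bounded as $r$ grows (§5). Weyl's inequality removes the last small deficit (§4), and Fourier analysis finishes the proof (§§6–7). We repeatedly discard events of small probability, so we do not prove the conjectured mean value estimates.

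Extracting a prime $m$ from a variable and working modulo $m^k$ goes back to Davenport and Vaughan; see [13]. Brüdern and Wooley [4, 6, 7] showed that the entanglement of the equations can save variables. Lemma 4.1 ends with the argument of Brüdern's pruning lemma [2]. The roots used in §6, products of many primes with a short free cofactor, follow [8, 11].

## 2. Conventions and standard estimates

Put $\sigma=1/4$ if $k=4$, and $\sigma=2/(k(k-1))$ if $k\ge5$. In both cases $\sigma\le1/k\le 1/4$.

We choose an integer $n$ large in terms of $k$ and $s$, then $\delta>0$ small in terms of $n$, and then $\theta>0$ small in terms of $\delta$. The parameter $P$ tends to infinity. The constants in $O(\delta)$ and $O(\theta)$ depend only on $k,s,n$. Other implied constants may depend on all fixed parameters and on $\varepsilon$. In §§3–5 they are uniform in the random variables, functions and matrices considered.

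Let $M=P^{1/n}$, and let $\mathcal P$ be the set of primes in $(M^{1-\theta},M]$. Then $|\mathcal P|\ge M^{1-\theta}$. A *random product* is $y=m_1\cdots m_n$, where the $m_i$ are independent and uniform on $\mathcal P$. It lies in $(P^{1-\theta},P]$ and takes each value with probability $O(P^{-1+\theta})$.

### Information

All random variables take finitely many values. If $U$ has law $\mu_U$, define the random variables
$$\iota(U)=-\log_P\mu_U(U),\qquad \iota(U\mid V)=\iota(U,V)-\iota(V)\ge0 .$$
For real random variables, $A\lesssim A'$ means that $A\le A'+O(\delta)$ outside an event of probability $O(P^{-\delta})$. A bounded number of such relations may be combined freely.

**Lemma 2.1.**

(a) *Let $L(v)$ be a finite set for each value $v$ of $V$. Outside an event of probability at most $P^{-\delta}$, the condition $U\in L(V)$ implies $\iota(U\mid V)\le\log_P|L(V)|+\delta$.*

(b) *We have $\iota(U\mid V,W)\lesssim\iota(U\mid W)$.*

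*Proof.* Given $V=v$, the elements of $L(v)$ with conditional probability below $P^{-\delta}/|L(v)|$ have total conditional probability at most $P^{-\delta}$. This gives (a). For (b), apply Markov's inequality to
$$\mathbb E\,P^{\iota(U\mid V,W)-\iota(U\mid W)}\le\sum_{u,v,w}\Pr(v,w)\Pr(u\mid w)=1.\qquad\square$$

### Weyl sums

Write $e(t)=e^{2\pi it}$ and $S(q,a)=\sum_{w=1}^qe(aw^k/q)$. Define the height
$$H_U(\alpha)=\min_{q\in\mathbb N,\ a\in\mathbb Z}\big(q+U^k|q\alpha-a|\big).$$
Let $U\ge1$, let $I\subset[0,U]$ be an interval, and let $\alpha=a/q+\beta$ with $(a,q)=1$. By [14, Theorems 4.1 and 4.2] we have $S(q,a)\ll q^{1-1/k}$ and
$$\sum_{w\in I}e(\alpha w^k)=\frac{S(q,a)}q\int_Ie(\beta t^k)\,dt+O\big(q^{1/2+\varepsilon}(1+U^k|\beta|)^{1/2}\big).\tag{2.1}$$
For all $\alpha$ we also have
$$\sum_{w\in I}e(\alpha w^k)\ll U^{1-\sigma/2+\varepsilon}+UH_U(\alpha)^{-1/k}.\tag{2.2}$$
To see this, choose $q\le U^{k-1}$ with $|q\alpha-a|\le U^{1-k}$. If $q\le U$, use (2.1). If $q>U$, use the bound
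$$\sum_{w\in I}e(\alpha w^k)\ll U^{1+\varepsilon}(q^{-1}+U^{-1}+qU^{-k})^{\sigma/2}.$$
This is Weyl's inequality [14, Lemma 2.4] for $k=4$, and [1, Theorem 5] for $k\ge5$.

## 3. Adding a power to an arbitrary random integer

**Proposition 3.1.** *Let $Z$ be a random integer, let $y$ be an independent random product, and put $T=Z+y^k$. Then*
$$\iota(T)-\iota(Z)\gtrsim\min\Big\{1,\frac{k-\iota(Z)}{k-1}\Big\}-\frac kn .$$

The proof rests on a dichotomy for each prime factor $m$ of $y$. If $Z$ is badly distributed modulo $m^k$, then $m$ can be recognised from $T$. Otherwise, fixing $Z$ modulo $m^k$ uses up a large part of the information in $Z$, and this cannot happen for too many of the primes.

*Proof.* Write $\mathbf m=(m_1,\dots,m_n)$. Let $\iota^*=n\iota$ denote information in base $M$. For $I\subset\{1,\dots,n\}$ put
$$\mathbf m_I=(m_i)_{i\in I},\qquad d_I=\prod_{i\in I}m_i,\qquad V_I=(\mathbf m_I,\ Z\bmod d_I^k),\qquad \ell(I)=n-|I|,$$
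$$z(I)=\iota^*(Z\mid V_I),\qquad u(I)=\iota^*(\mathbf m\mid T,\mathbf m_I).$$
For $i\notin I$ let
$$u_i(I)=u(I)-u(I\cup\{i\})=\iota^*(m_i\mid T,\mathbf m_I).$$
We claim that
$$u_i(I)\lesssim1,\qquad u(I)\lesssim\sum_{i\notin I}u_i(I),\tag{3.1}$$
$$u_i(I)\lesssim\max\{0,\ z(I)-z(I\cup\{i\})-k+1\}\quad\text{if }\ell(I)\ge k,\tag{3.2}$$
$$u(I)\lesssim\max\{0,\ z(I)-\ell(I)\}.\tag{3.3}$$
The relations (3.1) follow from Lemma 2.1 and the chain rule.

Since $T\equiv Z\pmod{d_I^k}$, the variable $V_I$ is determined by $(T,\mathbf m_I)$. Condition on a value of $V_I$, and write $Z=b+d_I^kZ'$ and $y=d_Iy'$. Then $T=b+d_I^k(Z'+y'^k)$, and $Z'$ is independent of the remaining primes. It therefore suffices to prove (3.2) and (3.3) for $I=\varnothing$, uniformly in $Z$, when $y$ is a product of $\ell\le n$ independent uniform elements of $\mathcal P$.

*Proof of (3.2).* Put
$$\rho=z(\varnothing)-z(\{i\})=\iota^*(Z\bmod m_i^k\mid m_i).$$
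Fix $\lambda\ge0$. For $p\in\mathcal P$, let $\mathcal R_p$ be the set of classes $b\bmod p^k$ with $\Pr(Z\equiv b)\ge M^{-\lambda}$. Then $|\mathcal R_p|\le M^\lambda$. Define
$$L(t)=\{p\in\mathcal P: t\bmod p^k\in\mathcal R_p\}.$$
If $\rho\le\lambda$, then $m_i\in L(T)$.

At most $\ell$ members of $L(T)$ divide $y$. For fixed $p$, the product $y$ lies in any given class modulo $p^k$ with probability at most
$$\ell!\,|\mathcal P|^{-\ell}(M^\ell p^{-k}+1)\ll M^{-k+O(\theta)},$$
because $\ell\ge k$. A unit modulo $p^k$ has at most $k$ roots of order $k$. Since $Z$ and $y$ are independent, it follows that
$$\Pr\big(p\nmid y,\ p\in L(T)\big)\ll M^{\lambda-k+O(\theta)}.$$
Hence $\mathbb E|L(T)|\ll1+M^{\lambda-k+1+O(\theta)}$. By Markov's inequality and Lemma 2.1(a), outside an event of probability $O(P^{-\delta})$,
$$\rho\le\lambda\quad\Longrightarrow\quad\iota^*(m_i\mid T)\le\max\{0,\lambda-k+1\}+O(\delta).$$
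Apply this to all multiples $\lambda$ of $\delta$ in $[0,k+1]$. Since $\rho\lesssim k$ by Lemma 2.1(a), we obtain (3.2).

*Proof of (3.3).* Let $\mathcal Z_\lambda$ be the set of values of $Z$ having probability at least $M^{-\lambda}$. Now let $L(t)$ be the set of tuples in $\mathcal P^\ell$ whose product $\tilde y$ satisfies $t-\tilde y^k\in\mathcal Z_\lambda$. If $z(\varnothing)\le\lambda$, then $\mathbf m\in L(T)$.

The equation $y^k-\tilde y^k=h$ holds for $O(M^\ell)$ pairs of tuples if $h=0$. By the divisor bound, it holds for $O(M^\theta)$ pairs if $h\ne0$. Since $|\mathcal Z_\lambda|\le M^\lambda$, we get
$$\mathbb E|L(T)|\ll M^{O(\theta)}(1+M^{\lambda-\ell}).$$
Argue as before, using the multiples of $\delta$ in $[0,2n+1]$. This proves (3.3) when $z(\varnothing)\le2n$. For larger $z(\varnothing)$ it follows from (3.1).

*Combining the claims.* Outside an event of probability $O(P^{-\delta})$, all instances of (3.1)–(3.3) hold with an error $\eta=O(\delta)$. We may assume $\eta<1/(10n)$. Fix such an outcome, and put
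$$\Pi(I)=z(I)-\ell(I)-(k-1)u(I).$$

Suppose that $u(I)>k$. By (3.1) we have $\ell(I)\ge k$, and some $i\notin I$ has $\eta<u_i(I)\le1+\eta$. Then (3.2) gives
$$z(I)-z(I\cup\{i\})\ge k-1+u_i(I)-\eta,$$
and therefore
$$\Pi(I)-\Pi(I\cup\{i\})\ge(k-2)(1-u_i(I))-\eta\ge-(k-1)\eta .$$

If $u(\varnothing)>k$, adjoin such indices one at a time until we reach a set $J$ with $u(J)\le k$. Then $u(J)>k-1-\eta>\eta$, so (3.3) gives $z(J)\ge\ell(J)$. Hence $\Pi(J)\ge-k(k-1)$, and so $\Pi(\varnothing)\ge-(k-1)(k+n\eta)$. Whether or not $u(\varnothing)>k$, we conclude that
$$u(\varnothing)\le k+n\eta+\max\Big\{0,\frac{z(\varnothing)-n}{k-1}\Big\}.$$

Finally, $(Z,\mathbf m)$ and $(T,\mathbf m)$ determine each other. Thus
$$\iota(T)-\iota(Z)=\iota(\mathbf m)-u(\varnothing)/n\ge1-\theta-u(\varnothing)/n,$$
and the proposition follows. $\square$

*Proof of Theorem 3.* Take $Z$ uniform on $\mathcal Z$. By Lemma 2.1(a), $\iota(T)\lesssim\log_P|\mathcal Z+\{1^k,\dots,P^k\}|$. Apply Proposition 3.1 with $n$ large and $\delta$ small in terms of $\varepsilon$. $\square$

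## 4. Removing a small deficit

Proposition 3.1 reduces the deficit $k-\iota(Z)$ only geometrically. We now use Weyl's inequality to remove it. Restricting to coprime pairs in the next lemma eliminates the large Gauss sums at prime power moduli.

**Lemma 4.1.** *Let $1\le Y\le P$ and $\mathcal Y=\mathbb Z\cap(YP^{-\theta},Y]$. For every finitely supported $g:\mathbb Z\to[0,\infty)$,*
$$\sum_{\substack{w,w'\in\mathcal Y\\(w,w')=1}}\sum_zg(z)g(z+w^k-w'^k)\ll P^{O(\theta)}Y^2\big(Y^{-k}\|g\|_1^2+Y^{-\sigma}\|g\|_2^2\big).$$

*Proof.* Write $\operatorname{mob}$ for the Möbius function. The left side equals $\int_0^1\Theta(\alpha)|\hat g(\alpha)|^2\,d\alpha$, where
$$\Theta(\alpha)=\sum_d\operatorname{mob}(d)|f_d(\alpha)|^2,\qquad f_d(\alpha)=\sum_{w\in\mathcal Y,\ d\mid w}e(\alpha w^k).$$
The terms $d>Y^\sigma$ contribute $O(Y^{2-\sigma})$ to $\Theta$.

Suppose first that $H_Y(\alpha)>Y^{3/2}$. For $d\le Y^\sigma$ we have
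$$H_{Y/d}(\alpha d^k)\ge d^{-k}H_Y(\alpha)\ge Y^{1/2}.$$
By (2.2), $f_d(\alpha)\ll(Y/d)^{1-\sigma/2+\varepsilon}$. Hence $\Theta(\alpha)\ll Y^{2-\sigma+\varepsilon}$.

Otherwise $\alpha=a/q+\beta$, with $(a,q)=1$ and $q(1+Y^k|\beta|)\le Y^{3/2}$. By (2.1),
$$f_d(\alpha)=\frac{S(q,ad^k)}{dq}\,v(\beta)+O(Y^{3/4+\varepsilon}),\qquad v(\beta)=\int_{YP^{-\theta}}^Ye(\beta t^k)\,dt\ll\frac{P^{k\theta}Y}{1+Y^k|\beta|}.$$
Both $f_d$ and its main term are $O(Y/d)$. Since $\sigma\le1/4$, we obtain
$$\Theta(\alpha)=|v(\beta)|^2\sum_{d=1}^\infty\operatorname{mob}(d)\frac{|S(q,ad^k)|^2}{d^2q^2}+O(Y^{2-\sigma+\varepsilon}).$$
On separating the part of $d$ coprime to $q$, the series becomes
$$\prod_{p\nmid q}(1-p^{-2})\cdot q^{-2}\sum_{\substack{w,w'\bmod q\\(w,w',q)=1}}e\big(a(w^k-w'^k)/q\big).$$

The last sum factors over prime powers. For $q=p^h$ it equals $|S^*|^2+2\operatorname{Re}(S^*\overline{S^0})$, where $S^*$ and $S^0$ are the parts of $S(p^h,a)$ with $p\nmid w$ and $p\mid w$. If $h=1$, then $S^*\ll\sqrt p$ and $S^0=1$. If $h\ge2v_p(k)+2$, then $S^*=0$, as one sees by shifting $w$ by multiples of $p^{h-v_p(k)-1}$. Only boundedly many prime powers remain. The series is therefore $O(q^{-1+\varepsilon})$, and
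$$\Theta(\alpha)\ll P^{O(\theta)}Y^2\big(Y^{-\sigma}+q^{-1}(1+Y^{2k}\beta^2)^{-1}\big).$$

The second term may be dropped when $q>Y^\sigma$. For the other $q$ we use
$$\sum_{q\le Y^\sigma}\frac1q\sum_{a=1}^q\int_{\mathbb R}\frac{|\hat g(a/q+\beta)|^2}{1+Y^{2k}\beta^2}\,d\beta=\frac\pi{Y^k}\sum_{z,z'}g(z)g(z')e^{-2\pi|z-z'|/Y^k}\sum_{\substack{q\le Y^\sigma\\ q\mid z-z'}}1 .$$
By the divisor bound this is $\ll Y^{\sigma-k}\|g\|_2^2+Y^{\varepsilon-k}\|g\|_1^2$. Parseval's identity handles the term $Y^{-\sigma}$, and the lemma follows. $\square$

**Proposition 4.2.** *Let $\nu$ be the law of $y^k$, where $y$ is a random product. Suppose that $g:\mathbb Z\to[0,P^{-k+\Delta}]$ is supported on $|z|\le P^{k+O(\theta)}$, and that $\|g\|_1\le1$. Put $K=\max\{1,P^{\Delta-\sigma}\}$. Then there is a function $G$ with*
$$0\le G\le g*\nu,\qquad\|g*\nu-G\|_1\ll P^{-\delta},\qquad\|G\|_2^2\ll KP^{-k+O(\theta)}.$$

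*Proof.* Call $(z,d)$ *bad* if the class $z\bmod d^k$ has $g$-mass greater than $Kd^{1-k}$. This never happens for $d=1$. Let $G$ be the part of $g*\nu$ coming from the pairs $(z,y)$ for which no $(z,d)$ with $d\mid y$ is bad.

We first bound the discarded mass. Fix $1\le j\le n$. Let $b(z)$ be the probability that $(z,d)$ is bad when $d$ is a product of $j$ independent uniform elements of $\mathcal P$. Put $t=\lfloor n/j\rfloor$, and take independent copies $d_1,\dots,d_t$ of $d$. Their product $D$ lies in $[P^{(1-\theta)/2},P]$. They are pairwise coprime outside an event of probability $O(M^{-1/2})$.

When they are coprime, the $z$ for which every $(z,d_i)$ is bad occupy at most $D^{k-1}/K$ classes modulo $D^k$. Their total $g$-mass is therefore
$$\ll\frac{D^{k-1}}K\cdot\frac{P^{k+O(\theta)}}{D^k}\cdot P^{-k+\Delta}\ll P^{\sigma-1/2+O(\theta)}\ll M^{-1/2}.$$
Thus $\sum_zg(z)b(z)^t\ll M^{-1/2}$. Hölder's inequality gives
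$$\sum_zg(z)b(z)\ll M^{-1/(2n)}\le P^{-\delta}.$$
Summing over the subsets of the $n$ prime factors of $y$ bounds the discarded mass.

Next expand $\|G\|_2^2$ as a weighted count of solutions of $z+y^k=z'+y'^k$. Put $d=(y,y')$. Then $z$ and $z'$ lie in the same class $c\bmod d^k$, and this class is not bad. Let $g_c(z)=g(c+d^kz)$. Summing over the classes that are not bad, we have
$$\sum_c\|g_c\|_1^2\le Kd^{1-k},\qquad\sum_c\|g_c\|_2^2\le P^{-k+\Delta}.$$
Apply Lemma 4.1 to each $g_c$, with $Y=P/d$. This gives
$$\|G\|_2^2\ll P^{O(\theta)}\sum_{d\le P}d^{-2}\Big((d/P)^kKd^{1-k}+(d/P)^\sigma P^{-k+\Delta}\Big)\ll KP^{-k+O(\theta)}.\qquad\square$$

**Corollary 4.3.** *In Proposition 3.1, suppose also that $|Z|\le P^{k+O(\theta)}$. Then*
$$\iota(T)\gtrsim\min\{k,\ \iota(Z)+\sigma\}.$$

*Proof.* Let $\lambda\in[0,k]$ be a multiple of $\delta$. Apply Proposition 4.2, with $\Delta=k-\lambda$, to the law of $Z$ restricted to the event $\iota(Z)\ge\lambda$. Each of the sets
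$$\{t:\mu_T(t)>P^\delta G(t)\},\qquad\{t:G(t)>P^\delta\|G\|_2^2\}$$
has $G$-mass at most $P^{-\delta}$. So, outside an event of probability $O(P^{-\delta})$, the inequality $\iota(Z)\ge\lambda$ implies
$$\mu_T(T)\le P^{2\delta}\|G\|_2^2\le P^{-\min\{k,\lambda+\sigma\}+O(\delta)}.$$
Now let $\lambda$ vary. $\square$

## 5. From one equation to many

A *sum of type $(r,t)$*, where $0\le r\le t\le s$, is a random vector
$$\mathbf S=\mathbf a_1y_1^k+\dots+\mathbf a_ty_t^k\in\mathbb Z^r .$$
Here the $y_j$ are independent random products, and $(\mathbf a_1,\dots,\mathbf a_t)$ is any highly non-singular integer matrix with entries at most $P^{O(\theta)}$ in absolute value. Its *deficit* is $\operatorname{def}(\mathbf S)=kr-\iota(\mathbf S)$.

### The recursion

Let $t>r\ge1$. After permuting rows we may assume $a_{rt}\ne0$. Put
$$\mathbf S'=\mathbf S-\mathbf a_ty_t^k,\qquad Z=\lfloor S_r'/a_{rt}\rfloor,\qquad\mathbf W=\mathbf S'-Z\mathbf a_t,\qquad T=Z+y_t^k .$$
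Then $\mathbf S=\mathbf W+T\mathbf a_t$. The correspondences $\mathbf S'\leftrightarrow(\mathbf W,Z)$ and $\mathbf S\leftrightarrow(\mathbf W,T)$ are one-to-one. We have $|Z|\le P^{k+O(\theta)}$. Since $|W_r|<|a_{rt}|$, the vector $\mathbf W$ takes at most $P^{k(r-1)+O(\theta)}$ values.

The linear map $\pi(\mathbf v)=(a_{rt}v_i-a_{it}v_r)_{i<r}$ has kernel $\mathbb R\mathbf a_t$. So any $r-1$ of the vectors $\pi(\mathbf a_j)$ with $j<t$ are independent, and
$$\mathbf S''=\pi(\mathbf S')=\pi(\mathbf W)$$
is a sum of type $(r-1,t-1)$. Put $E=k(r-1)-\iota(\mathbf W)$. Then
$$0\lesssim E\le\operatorname{def}(\mathbf S''),\qquad k-\iota(Z\mid\mathbf W)=\operatorname{def}(\mathbf S')-E.\tag{5.1}$$

Define
$$\Phi(\Delta)=\max\big\{\min\{1,\Delta/(k-1)\},\ \min\{\Delta,\sigma\}\big\},\qquad\Psi(a,b)=a-\Phi(a-b).$$
The function $\Phi$ is non-decreasing and $1$-Lipschitz. Hence $\Psi$ is non-decreasing in both arguments. Also $\Psi(a+c,b+c)=\Psi(a,b)+c$.

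Apply Proposition 3.1 and Corollary 4.3 conditionally on $\mathbf W$. By (5.1), we obtain
$$\operatorname{def}(\mathbf S)\lesssim\Psi\big(\operatorname{def}(\mathbf S'),\operatorname{def}(\mathbf S'')\big)+k/n.\tag{5.2}$$

Call a function $D(r,t)$ a *barrier* if $D(0,t)\ge0$, $D(r,r)\ge(k-1)r$, and
$$D(r,t)\ge\Psi\big(D(r,t-1),D(r-1,t-1)\big)\qquad(t>r\ge1).$$
A sum of type $(r,r)$ determines all its $y_j$, so its deficit is at most $(k-1)r+O(\theta)$. By (5.2) and induction on $t$, every barrier satisfies
$$\operatorname{def}(\mathbf S)\lesssim D(r,t)+tk/n\tag{5.3}$$
for every sum $\mathbf S$ of type $(r,t)$.

**Lemma 5.1.** *If $t\ge kr+B$, there is a barrier with $D(r-i,t-1-i)<\sigma$ for $0\le i<r$.*

*Proof.* Let $(d_j)_{j\in\mathbb Z}$ be a sequence in $[0,1]$ that vanishes for large $j$. Suppose that, for every $j$,
$$d_j\le\sigma\qquad\text{or}\qquad(k-1)d_j\le d_j+d_{j+1}+\dots+d_{j+k-1}.\tag{5.4}$$
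Put $\psi(u)=\sum_{j\ge u}d_j$, and suppose that $\psi(u)\ge-u$ for all $u$. By (5.4),
$$\psi(u)-\psi(u+1)\le\Phi\big(\psi(u)-\psi(u+k)\big).$$
So $D(r,t)=\psi(t-kr)$ is a barrier. It has the required property if $\psi(B-1)<\sigma$.

*The case $k=4$.* Take $d_j=1$ for $j\le-5$, take $d_j=0$ for $j\ge5$, and take
$$(d_{-4},\dots,d_4)=(0.9,\ 0.75,\ 0.6,\ 0.5,\ 0.4,\ 0.35,\ 0.25,\ 0.25,\ 0.2).$$
Each term exceeding $1/4$ is at most half the sum of the next three, so (5.4) holds. The function $\psi(u)+u$ is non-decreasing and equals $0.2$ for $u\le-4$. Finally $\psi(4)=0.2<\sigma$.

*The case $k\ge5$ and $B=\lceil k^2\log k\rceil$.* Let $j_0=\lceil\sigma^{-1}\log\sigma^{-1}\rceil$. Take $d_j=1$ for $j\le0$, take $d_j=(1-\sigma)^j$ for $0<j<j_0+k$, and take $d_j=0$ otherwise. Clearly $\psi(u)\ge-u$. For $j\ge j_0$ we have $d_j<\sigma$. For $j<j_0$, condition (5.4) follows from
$$\sum_{i=0}^{k-1}(1-\sigma)^i\ge k-\tfrac12\sigma k(k-1)=k-1.$$
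Since $j_0+k\le(k^2-k)\log k+k+1\le B$, we have $\psi(B-1)<\sigma$.

*The remaining case.* Let $N_t$ be the number of successes in $t$ independent trials with success probability $1/k$. Put
$$D(r,t)=k\,\mathbb E\max\{0,r-N_t\}.$$
Then $D(0,t)=0$ and $D(r,r)=(k-1)r$. With $a=D(r,t-1)$ and $b=D(r-1,t-1)$, we have $0\le a-b\le k$ and $D(r,t)=a-(a-b)/k$. Since $\Phi(\Delta)\ge\Delta/k$ on $[0,k]$, the function $D$ is a barrier.

The mean $\lambda=(t-1)/k$ of $N_{t-1}$ is at least $r+\sqrt{2r\Lambda}+2\Lambda$. Hence $(\lambda-r)^2\ge2\lambda\Lambda$. Using $N_{t-1}\le N_{t-1-i}+i$ and Chernoff's inequality, we get
$$D(r-i,t-1-i)\le D(r,t-1)\le kr\,e^{-(\lambda-r)^2/(2\lambda)}\le k^{-2}<\sigma.\qquad\square$$

**Proposition 5.2.** *Let $t\ge kr+B$, and let $\mu$ be the law of a sum of type $(r,t)$. Then there is $\mu'$ with*
$$0\le\mu'\le\mu,\qquad\|\mu-\mu'\|_1\ll P^{-\delta},\qquad\|\mu'\|_2^2\ll P^{-kr+O(\theta)}.$$

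*Proof.* We prove the corresponding statement for the types $(r-i,t-i)$ by descending induction on $i$. The case $i=r$ is trivial. In the inductive step, write $(r,t)$ for the current type, and use the notation of the recursion.

Since $n$ is large and $\delta$ is small, (5.1), (5.3) and Lemma 5.1 show that
$$\iota(Z\mid\mathbf W)\ge k-\sigma$$
outside an event of probability $O(P^{-\delta})$. Let $g_{\mathbf w}$ be the conditional law of $Z$ given $\mathbf W=\mathbf w$, restricted to the points of mass at most $P^{-k+\sigma}$. Apply Proposition 4.2 with $\Delta=\sigma$. It gives $G_{\mathbf w}\le g_{\mathbf w}*\nu$ with $\|G_{\mathbf w}\|_2^2\ll P^{-k+O(\theta)}$.

By induction there is a function $\kappa:\mathbb Z^{r-1}\to[0,1]$ such that $\kappa\mu_{\mathbf S''}$ has mass $1-O(P^{-\delta})$ and
$$\|\kappa\mu_{\mathbf S''}\|_2^2\ll P^{-k(r-1)+O(\theta)}.$$
Put $\omega(\mathbf w)=\kappa(\pi(\mathbf w))\mu_{\mathbf W}(\mathbf w)$. Its push-forward under $\pi$ is $\kappa\mu_{\mathbf S''}$. So $\omega$ has the same mass, and its $\ell^2$ norm is no larger. Then
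$$\mu'(\mathbf w+z\mathbf a_t)=\omega(\mathbf w)G_{\mathbf w}(z)$$
has the required properties. $\square$

## 6. Approximation by local densities

We return to the fixed system $F$, and put $X=P^{1+\theta}$. Fix a modulus $q_0$, classes $\xi_j\bmod q_0$, and bounded open intervals $I_j$ whose closures avoid $0$.

Independently for each $j$, choose $(u,m_1,\dots,m_n)\in\mathbb Z\times\mathcal P^n$ uniformly among the tuples for which $x_j=um_1\cdots m_n$ satisfies
$$x_j\in XI_j,\qquad x_j\equiv\xi_j\pmod{q_0}.$$
Since $\sum_{m\in\mathcal P}1/m\asymp1$, there are $\asymp X$ such tuples. Each integer arises from $O(1)$ of them, so
$$\Pr(x_j=x)\ll1/X.\tag{6.1}$$

For $J\subset\{1,\dots,s\}$, let $F_J(\mathbf x)=\sum_{j\in J}\mathbf a_jx_j^k$, and let $\mu_J$ be its law. Always $1\le|u|\ll P^{2\theta}$, and each tuple has probability $O(|\mathcal P|^{-n})$. So $\mu_J$ is at most a constant times the sum of $P^{O(\theta)}$ laws of sums of type $(r,|J|)$, namely those with columns $u_j^k\mathbf a_j$.

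Suppose that $|J|\ge kr+B$. Apply Proposition 5.2 to each of these laws, and take the minimum of $\mu_J$ and the corresponding sum of truncated laws. This gives $\mu_J'$ with
$$0\le\mu_J'\le\mu_J,\qquad\|\mu_J-\mu_J'\|_1\ll P^{-\delta/2},\qquad\|\mu_J'\|_2^2\ll X^{-kr+O(\theta)}.\tag{6.2}$$

Put $\varphi_j(\alpha)=\mathbb E\,e(\alpha x_j^k)$. Let $G_j(a/q)$ be the average of $e(aw^k/q)$ over the residues $w\bmod qq_0$ with $w\equiv\xi_j\pmod{q_0}$. Let $V_j(\gamma)$ be the average of $e(\gamma t^k)$ over $I_j$. For $(a,q)=1$, Hua's bound [14, Theorem 7.1] and integration by parts give
$$G_j(a/q)\ll q^{-1/k+\varepsilon},\qquad V_j(\gamma)\ll(1+|\gamma|)^{-1}.\tag{6.3}$$

**Lemma 6.1.**

(a) *If $q\le M^{1/2}$, then*
$$\varphi_j(a/q+\beta)=G_j(a/q)V_j(X^k\beta)+O\big(q(1+X^k|\beta|)P^{-\theta}\big).$$

(b) *For all $\alpha$,*
$$|\varphi_j(\alpha)|^2\ll X^\varepsilon\big(H_X(\alpha)^{-1/k}+M^{-1/(2k)}\big).$$

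*Proof.* (a) Given the primes, with product $y$, the variable $x_j$ is uniform on a progression in $XI_j$ with difference $q_0y$ and $\gg P^\theta$ terms. Since $(y,q)=1$, the average of $e(ax^k/q)$ over any $q$ consecutive terms is $G_j(a/q)$. Partial summation gives (a).

(b) Write $x_j=mw$ with $m=m_1$. Each $w$ has bounded multiplicity. Split the range of $m$ into classes modulo $q_0$ and dyadic intervals $(N,2N]$, and apply Cauchy's inequality in $w$. By (2.2), for some $N$ with $M^{1-\theta}\ll N\le M$ and with $Y=X/N$,
$$|\varphi_j(\alpha)|^2\ll X^\varepsilon\Big(Y^{-\sigma/2}+N^{-2}\sum_{m,m'\in\mathcal P\cap(N,2N]}H_Y(\alpha h)^{-1/k}\Big),\qquad h=m^k-m'^k .$$
The first term is acceptable because $n$ is large. So is the contribution of the pairs with $m=m'$ or $H_Y(\alpha h)>N$.

For any other pair, let $q',a'$ attain the minimum defining $H_Y(\alpha h)$. The fraction $a'/(q'h)$ has denominator $O(N^{k+1})$ and lies within $NY^{-k}$ of $\alpha$. Since $Y\ge M^{n-1}$, all these fractions equal one reduced fraction $a/q$. With $\beta=\alpha-a/q$, we get
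$$H_Y(\alpha h)\ge\frac q{(q,h)}(1+Y^k|h\beta|)\gg H_X(\alpha)\frac{|m-m'|}{(q,h)N}.$$
Consequently
$$H_Y(\alpha h)^{-1/k}\ll H_X(\alpha)^{-1/k}\Big((q,h)+\frac N{|m-m'|}\Big).$$

If $d\mid(q,h)$ and $m\ne m'$, then $(d,mm')=1$. So, given $m$ and $d$, the prime $m'$ lies in $O(d^\varepsilon)$ classes modulo $d$. It follows that only $O(NX^\varepsilon)$ pairs have $(q,h)>N$, and these may be estimated trivially. It also follows that the sum of $(q,h)+N/|m-m'|$ over the other pairs is $O(N^2X^\varepsilon)$. This proves (b). $\square$

For $\mathbf b\bmod q$, write $q_j=q/(q,\mathbf a_j\cdot\mathbf b)$. A star on a sum denotes the condition $\gcd(q,\mathbf b)=1$.

**Lemma 6.2.** *If $|J|\ge kr+k+1$, then*
$$\sum_{\mathbf b\bmod q}^{*}\ \prod_{j\in J}q_j^{-1/k}\ll q^{-1-1/k+\varepsilon}.$$

*Proof.* The sum is multiplicative, so let $q=p^h$. By Cramer's rule, any $r$ indices include one with $q_j\gg q$. So for each $\mathbf b$ we can choose $k+1$ indices with $q_j\gg q$. Divide $kr$ of the others into $k$ blocks of size $r$. This shows that
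$$\prod_{j\in J}q_j^{-1/k}\ll q^{-1-1/k}\sum_{I\subset J,\ |I|=r}\ \prod_{j\in I}q_j^{-1}.$$
The map $\mathbf b\mapsto(\mathbf a_j\cdot\mathbf b)_{j\in I}$ modulo $q$ has fibres of bounded size, and $\sum_{c\bmod q}(q,c)/q\le h+1$. The sum is therefore $O((h+1)^rq^{-1-1/k})$, and the lemma follows. $\square$

Let $|J|\ge kr+B+1$. Since $B\ge k$, Lemma 6.2 applies. Define
$$\mathfrak S(\mathbf v)=\sum_{q\ge1}\sum_{\mathbf b\bmod q}^{*}e(-\mathbf b\cdot\mathbf v/q)\prod_{j\in J}G_j(\mathbf a_j\cdot\mathbf b/q),$$
$$\mathfrak J(\mathbf t)=\int_{\mathbb R^r}e(-\boldsymbol\gamma\cdot\mathbf t)\prod_{j\in J}V_j(\mathbf a_j\cdot\boldsymbol\gamma)\,d\boldsymbol\gamma .$$
For each $\boldsymbol\gamma$, all but at most $r-1$ indices satisfy $|\mathbf a_j\cdot\boldsymbol\gamma|\gg|\boldsymbol\gamma|$. So (6.3) and Lemma 6.2 show that both expressions converge absolutely. Truncating them at $q\le R$ and $|\boldsymbol\gamma|\le R$ causes an error $O(R^{-1/(2k)})$.

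**Proposition 6.3.** *If $|J|\ge kr+B+1$, there is $c>0$ such that, for every fixed $C$,*
$$\sum_{|\mathbf v|\le CX^k}\big|\mu_J(\mathbf v)-X^{-kr}\mathfrak S(\mathbf v)\mathfrak J(\mathbf v/X^k)\big|\ll X^{-c}.$$

*Proof.* We have $\hat\mu_J(\boldsymbol\alpha)=\prod_{j\in J}\varphi_j(\mathbf a_j\cdot\boldsymbol\alpha)$. Call a function on $(\mathbb R/\mathbb Z)^r$ *negligible* if its inverse Fourier transform has $\ell^1$ norm $O(X^{-c})$ on the box $|\mathbf v|\le CX^k$, for some $c>0$. By Cauchy's inequality, it suffices that its squared $L^2$ norm be $O(X^{-kr-2c})$.

Put $Q=P^{\delta/(8r)}$ and $R=P^{\theta/(2r+4)}$. Let $\mathfrak M(H)$ be the set of points $\mathbf b/q+\boldsymbol\beta$ with $q\le H$, $\gcd(q,\mathbf b)=1$ and $|\boldsymbol\beta|\le HX^{-k}$.

*Minor arcs.* Fix a smooth function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Place a copy of it, scaled by $QX^{-k}$, at each reduced fraction with denominator at most $Q$. The sum $\chi$ of these copies is a function on $\mathbb R/\mathbb Z$ with $0\le\chi\le1$. It equals $1$ where $H_X\le Q$, and its Fourier coefficients have $\ell^1$ norm $O(Q^2)$.

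Relabel so that $1,\dots,r\in J$, and put $\chi_j(\boldsymbol\alpha)=\chi(\mathbf a_j\cdot\boldsymbol\alpha)$. Then
$$(1-\chi_1\cdots\chi_r)\hat\mu_J=\sum_{j=1}^r\eta_j\,\hat\mu_{J\setminus\{j\}},\qquad\eta_j=\chi_1\cdots\chi_{j-1}(1-\chi_j)\,\varphi_j(\mathbf a_j\cdot\boldsymbol\alpha).$$
By Lemma 6.1(b), $|\eta_j|^2\ll X^\varepsilon Q^{-1/k}$. The Fourier coefficients of $\eta_j$ have $\ell^1$ norm $O(Q^{2r})$.

Use (6.2) to write $\mu_{J\setminus\{j\}}=\mu'+\mu''$. Then
$$\|\eta_j\hat\mu'\|_2^2\ll X^{-kr+O(\theta)}Q^{-1/k},$$
so $\eta_j\hat\mu'$ is negligible, as $\theta$ is small in terms of $\delta$. The inverse transform of $\eta_j\hat\mu''$ has $\ell^1$ norm $\ll Q^{2r}P^{-\delta/2}=P^{-\delta/4}$. Hence $(1-\chi_1\cdots\chi_r)\hat\mu_J$ is negligible.

*Pruning.* The function $\chi_1\cdots\chi_r$ equals $1$ on $\mathfrak M(R)$. It is supported in $\mathfrak M(Q^{r+1})$, because $\mathbf a_1,\dots,\mathbf a_r$ are independent. On $\mathfrak M(Q^{r+1})$, uniqueness of rational approximations of small height gives
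$$H_X(\mathbf a_j\cdot\boldsymbol\alpha)=q_j(1+X^k|\mathbf a_j\cdot\boldsymbol\beta|)\le M^{1/2}.$$
Dividing the indices into blocks as in Lemma 6.2, we also have
$$\prod_{j\in J}(1+X^k|\mathbf a_j\cdot\boldsymbol\beta|)^{-1/k}\ll(1+X^k|\boldsymbol\beta|)^{-1/k}\sum_{I\subset J,\ |I|=r}\ \prod_{j\in I}(1+X^k|\mathbf a_j\cdot\boldsymbol\beta|)^{-1}.$$
Each product over $I$ has integral $O(X^{-kr+\varepsilon})$ on $|\boldsymbol\beta|\le1$. Outside $\mathfrak M(R)$ we have $q>R$ or $X^k|\boldsymbol\beta|>R$. So Lemmas 6.1(b) and 6.2 give
$$\int_{\mathfrak M(Q^{r+1})\setminus\mathfrak M(R)}|\hat\mu_J|^2\,d\boldsymbol\alpha\ll X^{-kr+\varepsilon}R^{-1/k}.$$
This part is therefore negligible too.

*Major arcs.* The set $\mathfrak M(R)$ has measure $O(R^{2r+1}X^{-kr})$. By Lemma 6.1(a),
$$X^{kr}\int_{\mathfrak M(R)}\hat\mu_J(\boldsymbol\alpha)e(-\boldsymbol\alpha\cdot\mathbf v)\,d\boldsymbol\alpha=\mathfrak S(\mathbf v)\mathfrak J(\mathbf v/X^k)+O\big(R^{2r+3}P^{-\theta}+R^{-1/(2k)}\big).$$
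The error is $O(R^{-1/(2k)})$, uniformly in $\mathbf v$. This completes the proof. $\square$

## 7. Proofs of Theorems 1 and 2

Let $|J|\ge kr+B+1$. By absolute convergence and Fourier inversion, $\mathfrak J$ is the continuous density of $F_J$ under the uniform measure on $\prod_{j\in J}I_j$. Likewise $\mathfrak S=\prod_p\mathfrak S_p$, where $\mathfrak S_p$ is the continuous density on $\mathbb Z_p^r$ of $F_J$ under the uniform measure on $\prod_{j\in J}(\xi_j+q_0\mathbb Z_p)$.

For $p\nmid q_0$, Lemma 6.2 and the bound $S(q,a)\ll q^{1-1/k}$ give
$$\mathfrak S_p=1+O(p^{-1-1/(2k)}),$$
with a constant depending only on $F$. Hence there is a finite set $\Sigma_0$ of primes, depending only on $F$, with the following property. If $\Sigma\supset\Sigma_0$ and $\Sigma$ contains the prime factors of $q_0$, then $\prod_{p\notin\Sigma}\mathfrak S_p\ge1/2$.

Let $\Sigma\supset\Sigma_0$ be finite. Suppose we are given points $\boldsymbol\xi^{(p)}\in\mathbb Z_p^s$ for $p\in\Sigma$, and $\boldsymbol\xi^{(\infty)}\in\mathbb R^s$, with all coordinates non-zero. Take $q_0$ to be a power of $\prod_{p\in\Sigma}p$. Choose the classes and intervals so that $\xi_j^{(p)}\in\xi_j+q_0\mathbb Z_p$ and $\xi_j^{(\infty)}\in I_j$.

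For each $w\in\Sigma\cup\{\infty\}$, the map $F_J$ is a submersion at $\boldsymbol\xi^{(w)}$. By the implicit function theorem, its density has a positive lower bound on some bounded open neighbourhood $\mathcal U_w$ of $F_J(\boldsymbol\xi^{(w)})$. Proposition 6.3 now gives the following statement.

> **(∗)** All but $O(X^{kr-c})$ of the $\mathbf v\in\mathbb Z^r$ with $\mathbf v/X^k\in\mathcal U_\infty$ and $\mathbf v\in\mathcal U_p$ for all $p\in\Sigma$ satisfy $\mu_J(\mathbf v)\gg X^{-kr}$.

### Proof of Theorem 1

A non-zero solution of $F=0$ over a completion of $\mathbb Q$ has at least $r+1$ non-zero coordinates. It is therefore non-singular. By the implicit function theorem, it is a limit of solutions with all coordinates non-zero.

Assume that local solutions exist everywhere, and let $\Sigma\supset\Sigma_0$ be any finite set of primes. Choose solutions $\boldsymbol\xi^{(w)}$ for $w\in\Sigma\cup\{\infty\}$ with all coordinates non-zero. Scale them so that the $p$-adic ones are integral and the real one lies in $(-1,1)^s$. We take all the $I_j$ inside $(-1,1)$.

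Partition the indices into $J_1$ and $J_2$, with $|J_1|=kr+B+1$ and $|J_2|\ge kr+B$. Apply (∗) to $J_1$. Let $\mathcal E$ be the exceptional set, so that $|\mathcal E|\ll X^{kr-c}$.

Now construct the variables $x_j$ with $j\in J_2$, independently of those with $j\in J_1$. Use the same $X$, $n$ and $\delta$, but replace $\theta$ by a number $\theta_2$ that is small in terms of $c$. We have
$$-F_{J_2}(\boldsymbol\xi^{(w)})=F_{J_1}(\boldsymbol\xi^{(w)}).$$
So, if the modulus used for $J_2$ is large enough and its intervals are short enough, the vector $\mathbf v=-F_{J_2}(\mathbf x)$ always satisfies the local conditions in (∗). By (6.2) and Cauchy's inequality,
$$\Pr(\mathbf v\in\mathcal E)\ll X^{-\delta/3}+\big(X^{kr-c}X^{-kr+O(\theta_2)}\big)^{1/2}=o(1).$$
Therefore
$$\Pr\big(F(\mathbf x)=0\big)=\mathbb E\,\mu_{J_1}(\mathbf v)\gg X^{-kr}.$$

By (6.1), there are $\gg X^{s-kr}$ integer solutions with $0<|x_j|\le X$. Taking the moduli large and the intervals short makes these solutions $\mathbf x$ arbitrarily close to $\boldsymbol\xi^{(p)}$ for $p\in\Sigma$, with $\mathbf x/X$ arbitrarily close to $\boldsymbol\xi^{(\infty)}$. This proves the Hasse principle, weak approximation and the lower bound. $\square$

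### Proof of Theorem 2

Take $J=\{1,\dots,s\}$. The first assertion follows from (∗), with any choice of local points for which the $I_j$ can be taken inside $(0,1)$.

For the second assertion, put $X=N^{1/k}$ and $\Sigma=\Sigma_0$. For each hyperplane spanned by $r-1$ of the columns, choose a primitive integral linear form $L$ that defines it. Fix $\eta>0$, and define compact sets
$$\mathcal K_p=\{\mathbf v\in F(\mathbb Z_p^s):|L(\mathbf v)|_p\ge\eta\text{ for all }L\}\qquad(p\in\Sigma),$$
$$\mathcal K_\infty=\{\mathbf v\in F([0,\infty)^s):|\mathbf v|\le1,\ |L(\mathbf v)|\ge\eta\text{ for all }L\}.$$
The second set is compact because a finitely generated cone is closed.

Every point of $\mathcal K_w$ is a value $F(\boldsymbol\xi)$ in which $\boldsymbol\xi$ has at least $r$ non-zero coordinates. By the implicit function theorem, we may take all coordinates to be non-zero, and positive when $w=\infty$. So $\prod_w\mathcal K_w$ is covered by finitely many products $\prod_w\mathcal U_w$ to which (∗) applies with positive $x_j$.

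Hence all but $o(N^r)$ of the $\mathbf v\in\mathbb Z^r$ with $\mathbf v/N\in\mathcal K_\infty$ and $\mathbf v\in\mathcal K_p$ for all $p\in\Sigma$ are values of $F$ on $\mathbb N^s$. Every other locally representable $\mathbf v$ with $|\mathbf v|\le N$ satisfies $|L(\mathbf v)|<\eta N$ or $|L(\mathbf v)|_p<\eta$, for some $L$ and some $p\in\Sigma$. For large $N$ there are $O(\eta N^r)$ such vectors, with a constant depending only on $F$. Letting $\eta\to0$ completes the proof. $\square$
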